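\documentclass[11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ov}{ov}

\title{On finitely generated Engel groups of prime exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that there is an integer $n$ such that, for every sufficiently large prime $p$, some infinite two-generated group satisfies both $x^p=1$ and the $n$-Engel law. Thus Engel groups of finite exponent need not be locally finite. We also show that free $n$-Engel groups contain free subsemigroups for large $n$, which answers a question of Shirshov. The groups are limits of hyperbolic groups, with the Engel relations imposed by Dehn fillings of subgroups generated by two elements of order~$p$.
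\end{abstract}

\maketitle

\section{Introduction}

The Engel commutators of two group elements $x$ and $y$ are $[x,_0y]=x$ and $[x,_{n+1}y]=[[x,_ny],y]$. A group is an \emph{Engel group} if each of these sequences reaches the identity, and an \emph{$n$-Engel group} if $[x,_ny]=1$ is a law in it; see \cite{Tra11} for a survey. Finitely generated Engel groups that are not nilpotent were first found by Golod \cite{Gol69}. Petschick \cite{Pet23} obtained a second family among branch groups, by a method that treats periodicity and the Engel condition on the same footing.

Both families correspond to the General Burnside Problem. The groups are residually finite, so by theorems of Zelmanov \cite{Zel91} and Wilson \cite{Wil91} they have neither finite exponent nor bounded Engel length. For periodic groups, the bounded problem was settled by Novikov and Adian \cite{NA68}. For Engel groups it takes the following forms.
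\begin{enumerate}
\item Is every Engel group of finite exponent locally finite?
\item Is every $n$-Engel group locally nilpotent?
\end{enumerate}
The answer to question~(2) is positive for $n\le4$, the last case being due to Havas and Vaughan-Lee \cite{HV05}. A negative answer for large $n$ has long been expected \cite{Plo04}. Rips and Juh\'asz have pursued an approach through small cancellation in the presence of commutation relations (see also \cite{Juh09}), but we know of no published solution, and the question is listed as open in \cite{dEl26}. We answer question~(1), with groups that satisfy both laws at once and so answer question~(2) as well.

\begin{theorem}\label{thm:main}
There are integers $n$ and $p_0$ such that, for every prime $p\ge p_0$, there is an infinite two-generated $n$-Engel group of exponent $p$. For the same $n$ and $p$ there is an infinite finitely generated simple $n$-Engel group of exponent $p$.
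\end{theorem}

The Engel length does not depend on the prime. This allows us to treat a further problem. A \emph{positive law} is a law $u=v$ in which $u$ and $v$ are distinct words without inverses. Nilpotent groups and groups of finite exponent satisfy such laws. Shirshov asked \cite[Problem~2.82]{Kou}:
\begin{enumerate}
\item[(3)] Can the variety of $n$-Engel groups be defined by positive laws?
\end{enumerate}
This is so for $n\le4$, see \cite{Shi63,Tra99}. For large $n$ it fails in the strongest way.

\begin{theorem}\label{thm:positive}
For all sufficiently large $n$, the two generators of the free $n$-Engel group of rank two generate a free semigroup. In particular, the $n$-Engel law implies no positive law.
\end{theorem}

We work within the approach to the Burnside problem of Delzant and Gromov \cite{DG08}, as developed by Coulon \cite{Cou14,Cou16}. The cone-off construction, the lifting of small isometries and the rescaling induction are theirs. Engel words do not satisfy a small cancellation condition, since each half of such a word is almost the inverse of the other. We therefore apply small cancellation to subgroups. The Engel law says that $y$ commutes with some term of the sequence $z_{i+1}=z_iyz_i^{-1}$. If $y$ and $z_0$ have order $p$ and are far apart, then $\gen{y,z_{30}}$ is a free product whose tree has small overlap with all other such trees of comparable size (Lemma~\ref{lem:rigid}). The relation is then imposed by a Dehn filling of this subgroup, in the sense of \cite{DGO17}. To obtain a uniform $n$, we show that every sequence $(z_i)$ either ends or reaches the required size in bounded time (Lemma~\ref{lem:escape} and Proposition~\ref{prop:fill}).

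The last section contains some open questions.

\section{Tame actions and Engel sequences}

\subsection*{Preliminaries and notation}
Throughout, $p\ge5$ is a prime. A constant is \emph{absolute} if it depends neither on $p$ nor on the group or space at hand, and $O(t)$ is a quantity bounded by an absolute multiple of $t$. We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$.

All spaces are length spaces. A hyperbolic space comes with a hyperbolicity constant $\delta>0$, which is rescaled with the metric. A geodesic means a path that is shortest up to a negligible error. For isometries $g,y,z$ put
\[
|g|_x=|gx-x|,\qquad \|g\|=\lim_{a\to\infty}|g^a|_x/a,\qquad m(y,z)=\inf_x\max\{|y|_x,|z|_x\}.
\]
We use approximation by trees, stability of quasi-geodesics and the following standard facts freely, see \cite{CDP90} and \cite[Section~2]{Cou14}. A finite group has an orbit of diameter at most $10\delta$. A loxodromic $g$ translates its axis by $\|g\|$, up to $O(\delta)$. Any $g$ moves the midpoint of $[x,gx]$ by at most $\|g\|+O(\delta)$. If $g$ moves two points by at most $r$, it moves the geodesic between them by at most $r+O(\delta)$. We fix an absolute $\kappa$ such that $\kappa\delta$ is much larger than these errors and those in the proofs of Lemmas~\ref{lem:normal} and~\ref{lem:escape}.

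The \emph{Engel sequence} of a pair $(y,z)$ is
\[
z_0=z,\qquad z_{i+1}=z_iyz_i^{-1}.
\]
The pair \emph{dies by time $i$} if $z_i$ commutes with $y$. It is a \emph{conjugate pair} if $z=y^x$ for some $x$. In that case induction gives $z_i=y^i\,y^{[x,_iy]}\,y^{-i}$, so the pair dies by time $i$ if and only if $[x,_{i+2}y]=1$. Note that $m(y,z_{i+1})\le3m(y,z_i)$.

\subsection*{Tame actions}
Let $E$ be an abelian subgroup of a group $G$, and let $g_1,\dots,g_r\in G$. The graph $\Lambda(E;g_1,\dots,g_r)$ has vertex set $E$, and an edge labelled $i$ from $f$ to $f^{g_i}$ whenever both elements lie in $E$. Loops are allowed.

\begin{definition}
The group $G$ is \emph{sparse} if its finite subgroups are elementary abelian $p$-groups and every component of every graph $\Lambda(E;g_1,\dots,g_r)$ has at most $2^r-1$ edges.
\end{definition}

This condition plays the part of the invariant $\nu$ of \cite{Cou16}. For $r=1$ it says:
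\begin{equation}\label{eq:three}
\text{if $f,f^g,f^{g^2}$ commute pairwise, then $f^g=f$.}
\end{equation}
In a hyperbolic group it suffices to check the condition for finite $E$. Indeed, the normaliser of a finite subgroup then centralises it. As there are no involutions, each infinite maximal virtually cyclic subgroup has the form $\gen s\times F$ with $F$ finite. So a vertex of infinite order carries only loops.

\begin{definition}
A metrically proper cobounded action of a sparse group $G$ on a $\delta$-hyperbolic space $X$ is \emph{tame}, with constants $(\delta,A,\varepsilon)$, if
\begin{enumerate}
\item[(T1)] $\|g\|\ge\varepsilon$ for every $g$ of infinite order;
\item[(T2)] two elements commute if they both move two points at distance at least $A$ by at most $\kappa\delta$;
\item[(T3)] if $g$ has finite order and $|g|_x\le\kappa\delta$, then $|g^a|_x\le A$ for all $a$.
\end{enumerate}
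\end{definition}

The \emph{core} $C_g$ of an element of order $p$ is the set of points whose $\gen g$-orbit has diameter at most $10\delta$. The core of a loxodromic element is the union of the quasi-geodesic lines, with additive error $O(\delta)$, that join its fixed points. Cores are $O(\delta)$-quasi-convex, and $C_{g^a}=C_g$ if $g^a\ne1$. A tame action is \emph{normalised} if $\delta\le1$ and
\begin{enumerate}
\item[(N1)] for all $r\ge0$, two elements commute if they both move two points at distance at least $100r+1$ by at most $r$;
\item[(N2)] for all $g\ne1$ and all $x$, the numbers $|g|_x$ and $2d(x,C_g)+\|g\|$ differ by at most $1$.
\end{enumerate}
These properties survive shrinking the metric. By (N2),
\begin{equation}\label{eq:roots}
|g|_x\le|w|_x+2\quad\text{if $g^2=w$, or if $w$ has finite order and $g\in\gen w$.}
\end{equation}

\begin{lemma}\label{lem:normal}
A tame action becomes normalised after rescaling by a factor depending only on its constants. Consequently, tameness is preserved by equivariant quasi-isometries, with controlled constants.
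\end{lemma}

\begin{proof}
Let $g$ and $h$ move both ends of a geodesic of length at least $100r+A+O(\delta)$ by at most $r$. Away from the ends, they act on it as translations of length at most $r$, up to $O(\delta)$. Hence $c=[g,h]$ and its conjugates by $g,g^2,h,h^2$ move a subsegment of length $A$ by $O(\delta)$, and they commute by (T2). By \eqref{eq:three}, $c$ commutes with $g$ and $h$. Then $g$, $g^h=gc$ and $g^{h^2}=gc^2$ commute pairwise, so $c=1$.

Now let $g\ne1$, and let $x_0$ be the midpoint of $[x,gx]$. If $g$ has finite order, (T3) gives $d(x_0,C_g)\le A+O(\delta)$. Otherwise put $N=\lceil\kappa\delta/\varepsilon\rceil$. Then
\[
2d(x_0,C_g)+N\|g\|-O(\delta)\le|g^N|_{x_0}\le N\|g\|+O(N\delta).
\]
In both cases $x_0$ is at bounded distance from $C_g$. This gives (N2), with a bounded error, when $\|g\|\le\kappa\delta$. For $\|g\|>\kappa\delta$ the estimate holds in every hyperbolic space with error $O(\delta)$. It remains to rescale.
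\end{proof}

\subsection*{Escape of Engel sequences}
An Engel sequence can stay bounded for a long time only if some element nearly reverses a long segment. Such elements do occur in our spaces: they are the square roots of rotations by a tiny angle. The next lemma allows for them.

\begin{lemma}[Escape]\label{lem:escape}
Let $G$ act tamely on $X$, and let $\ell\ge\kappa\delta$ and $\rho>0$. Let $V\subseteq X$ be a $G$-invariant set, possibly empty, whose points are at least $2\rho$ apart. For $v\in V$ let $\alpha_v\colon\Stab(v)\to\Z/p$ be a homomorphism that vanishes on the elements fixing a second point of $V$. Assume:
\begin{enumerate}
\item[(F)] if $|g^2|_x\le\kappa\delta$ and $|g|_x>\ell$, then $g$ fixes some $v\in V$ with $|x-v|\le\rho+\ell$ and $\alpha_v(g)\ne0$.
\end{enumerate}
Then there is $d_1=O(\ell)$ with the following property. For every $B$ there is $J$, depending only on $B$, $\ell$ and the tameness constants, such that a conjugate pair with $m(y,z)\ge d_1$ either dies by time $J$ or has $m(y,z_i)>B$ for some $i\le J$.
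\end{lemma}

\begin{proof}
Put $\tau=\|y\|=\|z_i\|$. Suppose first that $\tau\le10\ell$. For $g$ conjugate to $y$, the set $U_g=\{x:|g|_x\le20\ell\}$ is non-empty and quasi-convex, and $|g|_x=2d(x,U_g)+O(\ell)$. So $m(y,z)=D+O(\ell)$, where $D=d(U_y,U_z)$. Let $[x_0,c]$ be a shortest geodesic from $U_y$ to $U_z$. For $x,x'\in U_y$, the broken geodesic through $x,x_0,c,zx_0,zx'$ has Gromov products $O(\ell)$ at its corners. If $D/\ell$ is large, this gives $d(U_y,zU_y)\ge2D-O(\ell)$, and thus $m(y,z_1)\ge\frac32m(y,z)$. The lemma follows in this case.

Now let $10\ell<\tau\le B$. Let $\gamma$ be an axis of $y$, parametrised so that $y$ acts as $t\mapsto t+\tau$. All statements about positions are meant up to $O(\delta)$. Let $\sigma_i$ be the length of the overlap of $\gamma$ with the axis of $z_i$, or minus their distance if they do not meet. Then $m(y,z_i)\ge-\sigma_i$. By Lemma~\ref{lem:normal}, $\sigma_0$ is bounded above unless $y$ and $z$ commute.

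The axis of $z_{i+1}$ is $z_i\gamma$. The projections of $\gamma$ and $z_i\gamma$ to the axis of $z_i$ are intervals of length $\max\{\sigma_i,0\}$ that differ by a shift of $\tau$. Hence
\[
\sigma_{i+1}\le\sigma_i-\tau+O(\delta),
\]
unless $\sigma_i=\tau+O(\delta)$. In this exceptional case we call $i$ a \emph{fold}. At a fold, suppose that the overlap is $[0,\tau]$ and that $z_i$ moves $\tau$ to $0$; the other direction is symmetric. Then $z_i\gamma$ meets $\gamma$ along $[-\sigma_{i+1},0]$, and
\begin{equation}\label{eq:fold}
z_i\colon t\mapsto\tau-t\quad\text{on }[\tau,\tau+\sigma_{i+1}].
\end{equation}
In particular, if $\sigma_{i+1}$ is large, $z_{i+1}$ and $y$ translate their overlap in opposite directions.

By (F), an element $g$ reversing a segment of $\gamma$ of length $\tau$ fixes some $v\in V$ with $\alpha_v(g)\ne0$. This point lies within $\rho+\ell+O(\delta)$ of both ends, hence within $\rho+\ell-\tau/2+O(\delta)$ of the midpoint.

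\emph{After a fold, $\sigma_{i+1}\le3\tau/2+O(\delta)$.} Otherwise \eqref{eq:fold} shows that $y^2z_i$ reverses $[\tau,2\tau]$ and $y^3z_i$ reverses $[3\tau/2,5\tau/2]$. The corresponding points of $V$ are at distance at most $2\rho+2\ell-\tau/2+O(\delta)<2\rho$. So they coincide and are fixed by the loxodromic element $y$, which is absurd.

\emph{There are no six consecutive folds.} Suppose that $0,\dots,5$ are folds, and put $u_i=y^iz_iy^{-i}$. By \eqref{eq:fold} we may shift the parameter so that $u_1,\dots,u_4$ all act as $t\mapsto\tau-t$ on $[\tau,2\tau]$. The elements $a_i=yu_iy$, for $1\le i\le4$, then reverse $[0,\tau]$. They therefore fix one and the same $v\in V$, and $\alpha_v(a_i)\neq0$. The recursion reads $a_{i+1}=ya_iya_i^{-1}y$, and applying it twice gives
\[
a_{i+2}a_i=y\,(a_{i+1}a_i)\,y^{-1}.
\]
So, for $i=1,2$, the element $a_{i+1}a_i$ also fixes $y^{-1}v$, and $a_{i+2}a_i$ also fixes $yv$. Thus $\alpha_v$ vanishes on $a_2a_1$, $a_3a_1$ and $a_3a_2$. As $p$ is odd, $\alpha_v(a_1)=0$, a contradiction.

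If $i$ is a fold and $i+1$ is not, then $\sigma_{i+2}\le\tau/2+O(\delta)$, and no further fold occurs. So at all but at most five steps, $\sigma_i$ decreases by at least $\tau/2$.
\end{proof}

By \eqref{eq:roots}, the lemma applies to every normalised action, with $V=\varnothing$ and absolute $d_1$. In this case $J$ depends only on $B$, since (N1) bounds $\sigma_0$.

\subsection*{Rigidity of Engel trees}
Put $j=30$. The \emph{overlap} $\ov(Y,Y')$ of two subsets is the diameter of the intersection of their $5\delta$-neighbourhoods. A subset is \emph{strongly quasi-convex} if it is $2\delta$-quasi-convex and its length metric exceeds the ambient metric by at most $8\delta$. A sufficiently large neighbourhood of a quasi-convex set has this property.

Consider a normalised action and a large number $L$. An \emph{$L$-pair} is a pair $(y,z)$ of elements of order $p$ with $L\le m(y,z)\le3L$. By (N2), a shortest geodesic $e$ between $C_y$ and $C_{z_j}$ has length $2^jm(y,z)+O(1)$. By (N2) and ping-pong,
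\[
H=\gen{y,z_j}=\gen y*\gen{z_j},
\]
and $He$ is a quasi-convex copy of the Bass--Serre tree of $H$. The centraliser $F=C_G(H)$ preserves both cores, so it moves $e$ by $O(1)$ and is finite. Let $Y(y,z)$ be a strongly quasi-convex $O(1)$-neighbourhood of $(H\times F)e$.

\begin{lemma}[Rigidity]\label{lem:rigid}
There is an absolute $L_0$ such that the following holds for $L\ge L_0$ and all $L$-pairs $(y,z)$ and $(y',z')$. Put $Y=Y(y,z)$.
\begin{enumerate}
\item[(a)] If $\ov(Y,gY)\ge2^{j+5}L$, then $g\in H\times F$.
\item[(b)] If $\ov(Y,Y(y',z'))\ge2^{j+5}L$, then in every quotient of $G$ in which $(y,z)$ dies by time $t\ge j$, the pair $(y',z')$ dies by time $t+1$.
\end{enumerate}
\end{lemma}

The turns along $e$ form the paperfolding sequence, and the proof is modelled on recognisability arguments for Toeplitz sequences.

\begin{proof}
Suppose that there are counterexamples with $L\to\infty$. Multiplying $g$ by elements of $H$, or conjugating the second pair, we may assume that the overlap is near $e$, and in (b) also near the corresponding geodesic of the second pair. Divide the metrics by $m(y,z)$ and pass to an ultralimit. We obtain a real tree, on which the elements of bounded displacement in the ultraproduct of the groups act. Pointwise stabilisers of arcs are abelian by (N1), and the bound on the graphs $\Lambda$ passes to the ultraproduct. We write $\gen y$ and $\gen{z_i}$ for the ultraproducts of these cyclic groups. By (N2), all non-trivial elements of one of them have the same fixed set.

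Let $e_i=[o,c_i]$ be the bridge between the fixed sets of $y$ and $z_i$. It has length $2^i$, and $e_{i+1}=e_i\cup z_ie_i$. The group $H_i=\gen y*\gen{z_i}$ has Bass--Serre tree $T_i=H_ie_i$ and acts simply transitively on its edges, which we orient away from the orbit of $o$. We have $T_{i+1}\subseteq T_i$. Each edge of $T_{i+1}$ consists of two edges of $T_i$, with ends in $H_io$ and midpoint in $H_ic_i$. Since $z_i^2\ne1$,
\begin{equation}\label{eq:noflip}
\text{an element of $H_i$ taking an edge of $T_{i+1}$ to an edge of $T_{i+1}$ lies in $H_{i+1}$.}
\end{equation}
In particular it respects the orientations of these edges. The sets $Y$ converge to $T_j$. From now on, $F$ denotes the pointwise stabiliser of $e_8$.

\emph{Step 1. The group $F$ centralises $H_6$.} Let $A_i$ be the pointwise stabiliser of $e_i$, and let $f\in F$. The component of $f$ in $\Lambda(A_0;y,z)$ has a vertex set $\Omega$ with at most four elements. Put $\Omega_i=\Omega\cap A_i$.

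By induction on $i$, using $z_iz_{i-1}=z_{i-1}y$, the arc $e_{i+1}$ is a chain of edges $w_se_0$ that starts with $w_0=1$, ends with $z_i$, and has $w_s^{-1}w_{s+1}\in\{y^{\pm1},z^{\pm1}\}$. If $f'\in\Omega_{i+1}$, then all $f'^{\,w_s}$ lie in $A_0$, hence in $\Omega$. So conjugation by $z_i$ maps $\Omega_{i+1}$ into $\Omega_i$.

The sets $\Omega_0\supseteq\dots\supseteq\Omega_8$ are non-empty, so $\Omega_i=\Omega_{i+1}=\Omega_{i+2}$ for some $i\le6$. Then $z_i$ and $z_{i+1}$ permute this set, and they do so trivially because $p\ge5$. Thus $f$ commutes with $z_i$ and $z_{i+1}$, hence with $y$ and $z_6$.

It follows that $F$ fixes $T_6$ pointwise, and that an element fixing an arc of $T_8$ of length $2^9$ lies in $F$.

\emph{Step 2. Let $15\le l\le j$. If $T_l\cap g^{-1}T_l$ contains an arc $I$ of length greater than $2^l$, then $g\in H_lF$.} Let $i\in\{10,11\}$, and consider the shift along $I$ by $2^{i+1}$. On each edge of $T_i$ it is induced by an element of $H_i$, and on each edge of $g^{-1}T_i$ by an element of $g^{-1}H_ig$. Let $c$ be a midpoint of an edge of $T_{i+1}$, near the middle of $I$. The orientations of the edges of $T_{i+1}$ alternate along $I$. So by \eqref{eq:noflip}, no element of $H_i$ induces the shift on a neighbourhood of $c$.

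Suppose that $c$ is interior to an edge $e'$ of $g^{-1}T_i$, on which $h'$ induces the shift. One of the two edges of $T_i$ at $c$ shares an arc of length $2^{i-1}$ with $e'$. Let $h\in H_i$ induce the shift on that edge. By Step~1, $h^{-1}h'\in F$, so $h$ induces the shift on all of $e'$. This is a contradiction.

Hence $T_i$ and $g^{-1}T_i$ have the same vertices on $I$, for $i=10$ and $i=11$. So $g$ takes an oriented edge of $T_{10}$ to an oriented edge of $T_{10}$, and $g\in H_{10}F$.

Finally, suppose that $g\in H_iF$ with $i<l$. Then $T_{i+1}\cap g^{-1}T_{i+1}$ is a union of edges of $T_i$. As it contains $I$, it contains a whole edge of $T_{i+1}$, which $g$ takes to an edge of $T_{i+1}$. By \eqref{eq:noflip}, $g\in H_{i+1}F$. This completes Step~2, and the case $l=j$ proves~(a).

\emph{Step 3. The second pair.} We mark its data by primes; $e_0'$ has length $D\in[\frac13,3]$. The intersection $T_j\cap T_j'$ contains an edge of $T_j'$, and after conjugating the second pair we have $e_j'\subseteq T_j$. Choose $l$ with $2^l<2^{20}D\le2^{l+1}$, so that $18\le l\le21$. For $0\le r\le3$, the element $z'_{20+r}$ maps $e'_{20+r}$ into $T_j$, so it lies in $H_{l+r}F$ by Step~2. It fixes $c'_{20+r}$ but does not fix $T_j$ pointwise. Therefore $c'_{20+r}$ is a vertex of $T_{l+r}$.

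The cases $r=0,1$ show that $2^{20}D$ is a multiple of $2^l$, so $2^{20}D=2^{l+1}$. The case $r=3$ then shows that $o'$ is a vertex of $T_{l+3}$, so that $o'\in H_{l+2}o$. Conjugating by an element of $H_{l+2}$, we may assume that $e'_{21}=e_{l+2}$ as oriented arcs. Now $z'_{20}$ agrees with $z_{l+1}$ on $e_{l+1}$, and $z'_{19}$ agrees with $z_l$ on $e_l$. Hence
\[
z'_{20}\in z_{l+1}F,\qquad z'_{19}\in z_lF,\qquad y'=(z'_{19})^{-1}z'_{20}z'_{19}\in yF.
\]
So in almost all of the original groups, $(y',z'_{20})$ is conjugate to $(yf,z_{l+1}f')$, where $f$ and $f'$ commute with $y$, with $z_{l+1}$ and with each other. Since $l+1\ge19$, this gives~(b).
\end{proof}

\section{Small cancellation quotients of tame actions}

\subsection*{The cone-off construction}
Let $G$ have a normalised action on $X$. Let $\mathcal Y$ be a $G$-invariant family of unbounded strongly quasi-convex subsets, with finitely many orbits, such that $S_Y=\Stab(Y)$ acts coboundedly on $Y$. Choose subgroups $N_Y\trianglelefteq S_Y$ equivariantly, let $K$ be the subgroup they generate, and put $\bar G=G/K$ and $Q_Y=S_Y/N_Y$.

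The cone of radius $\rho$ over $Y$ is $Y\times[0,\rho]$, with $Y\times\{0\}$ collapsed to an \emph{apex}. The distance between $(x,r)$ and $(x',r')$ is that of two points of the hyperbolic plane with radii $r,r'$ and angle $\min\{\pi,d_Y(x,x')/\sinh\rho\}$. Attaching all cones to $X$ along $Y\times\{\rho\}$ gives a length space $\dot X$. The inclusion of $X$ is $1$-Lipschitz, and
\begin{equation}\label{eq:sinh}
d_X(x,x')\le\pi\sinh\bigl(d_{\dot X}(x,x')/2\bigr)\quad\text{for $x,x'\in X$ with $d_{\dot X}(x,x')<2\rho$.}
\end{equation}
Put $\bar X=\dot X/K$. We use two results from the literature. For the first see \cite[Section~6]{Cou14}; versions in which $N_Y$ need not act cocompactly are stated in \cite[Section~5.1]{Cou16} and \cite[Theorem~A.3]{CS21}.

\begin{theorem}[Small cancellation theorem]\label{thm:sc}
There are absolute $\delta_0,\delta_1,\Delta_0,\rho_0>0$ as follows. Suppose that $\rho\ge\rho_0$ and $\delta\le\delta_0$, that $\ov(Y,Y')\le\Delta_0$ for $Y\ne Y'$, and that each non-trivial element of each $N_Y$ moves every point of $X$ by at least $10\pi\sinh\rho$. Then:
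\begin{enumerate}
\item[(a)] $\dot X$ and $\bar X$ are $\delta_1$-hyperbolic;
\item[(b)] if $v$ is the apex over $Y$, then $\Stab(\bar v)=Q_Y$ and $B(\bar v,\rho/2)=B(v,\rho/2)/N_Y$;
\item[(c)] if $x$ is at least $\rho/10$ from all apices, then $B(x,\rho/20)$ maps isometrically onto $B(\bar x,\rho/20)$, and non-trivial elements of $K$ move $x$ by at least $\rho/10$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{Cartan--Hadamard theorem, \cite[Theorem~A.1]{Cou14}}]\label{thm:ch}
Let $\sigma\ge10^7\delta$. A length space is $300\delta$-hyperbolic if its balls of radius $\sigma$ are $\delta$-hyperbolic and its fundamental group is normally generated by loops of diameter at most $10^{-5}\sigma$.
\end{theorem}

We take $\delta_0,\Delta_0\le10^{-3}$. The proofs below determine, in this order, absolute constants
\[
\delta_2\ge\max\{1,\delta_1\},\qquad d=\kappa\delta_2,\qquad\ell\ge10^3\sinh(3d),\qquad d_1\ge\ell.
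\]
They come from Lemmas~\ref{lem:hyp}, \ref{lem:small} and~\ref{lem:escape}, and none of them depends on $\rho$. We then fix $\rho\ge\max\{\rho_0,10^{10}d_1\}$ once and for all, and assume the hypotheses of Theorem~\ref{thm:sc}.

\subsection*{Lifting}
The \emph{depth} of a point of $\dot X$ or $\bar X$ is its distance from $X$ or $X/K$. A point is \emph{regular} if its depth is at most $\rho/2$. An element that moves a point of depth greater than $r$ by at most $r$ fixes the apex of the corresponding cone.

Let $r\le\rho/100$, and let $x\in\dot X$ be regular. By Theorem~\ref{thm:sc}(c), an element of $\bar G$ moving $\bar x$ by at most $r$ has a unique preimage moving $x$ by at most $r$. We call it the \emph{small lift} at $x$. It has the same displacement. If the element moves all points of a regular path by at most $r$, its small lift is constant along the lifted path. Note also that $K$ is torsion-free. A subgroup of $\bar G$ is \emph{old} if it is the image of a finite subgroup of $G$.

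\begin{lemma}\label{lem:finite}
\begin{enumerate}
\item[(a)] A finite subgroup of $\bar G$ is old or fixes an apex. If a subgroup of $Q_Y$ is old or fixes a second apex, it is the image of a finite subgroup of $S_Y$.
\item[(b)] Suppose that, for every $Y$, two homomorphisms from a finite group to $S_Y$ are conjugate whenever they become conjugate in $Q_Y$. Then the same holds for $G\to\bar G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If a subgroup moves a regular point by at most $d$, its small lifts form a subgroup of $G$. This subgroup has a bounded orbit in $X$, by \eqref{eq:sinh} or by the cone metric, so it is finite. This gives the first claim. For the second, the subgroup moves a geodesic from the apex to a point outside the cone by at most $d$. Lift it at a point of depth $\rho/4$.

(b) We may assume that the two homomorphisms agree in $\bar G$. Their images almost fix points $x,x'\in X$, so their common image in $\bar G$ moves $[\bar x,\bar x']$ by at most $d$. Along regular parts of this geodesic, the conjugacy class of the small lift is constant. Where the geodesic enters and leaves a ball $B(\bar v,\rho/2)$, the two small lifts can be taken in one $S_Y$. They agree in $Q_Y$, so they are conjugate.
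\end{proof}

\begin{lemma}\label{lem:central}
Let $w\in G$ be loxodromic and lie in no $S_Y$. If $w$ moves some $x\in X$ by at most $\rho/1000$ in $\dot X$, then $C_G(w)\to C_{\bar G}(\bar w)$ is an isomorphism.
\end{lemma}

\begin{proof}
Put $r=\rho/1000$. Let $\bar x'$ be any point moved by at most $r$ by $\bar w$. Then $\bar w$ moves $[\bar x,\bar x']$ by at most $2r$. This geodesic never reaches depth $3r$, for otherwise, lifting it up to that point, we would find $w\in S_Y$ for some $Y$. So the whole geodesic lifts, and $w$ is the small lift of $\bar w$ at its end.

If $\bar w$ had finite order, we could take $\bar x'$ almost fixed by $\gen{\bar w}$, and $w$ would have finite order. As $C_G(w)$ is virtually cyclic and $K$ is torsion-free, the map is injective. If $\bar g$ centralises $\bar w$, take $\bar x'=\bar g\bar x$. The lifted geodesic ends at $gx$ for some preimage $g$ of $\bar g$. Both $w^g$ and $w$ are small lifts at $x$, so they are equal.
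\end{proof}

\subsection*{Burnside pieces and Engel pieces}
For $k\ge0$ let
\[
P_k=\gen{y,z\mid y^p,\ z^p,\ [y,z_k]},\qquad E_k=\gen{y,z_k}\le P_k,
\]
and let $\Gamma_k$ be the quotient of the Bass--Serre tree of $\gen y*\gen z$ by the kernel of the map onto $P_k$. We shall prove the following statement by induction on $k$.

\smallskip
\noindent$(\Pi_k)$ \emph{For all sufficiently large $p$, with constants independent of $p$:}
\begin{enumerate}
\item[(i)] \emph{The action of $P_k$ on $\Gamma_k$ is tame.}
\item[(ii)] \emph{For every $B$ there is $J$ such that a conjugate pair $(g,h)$ with $m(g,h_i)\le B$ for all $i\le J$ dies by time $J$.}
\item[(iii)] \emph{We have $E_k=\gen y\times\gen{z_k}$, and each finite subgroup is conjugate into $\gen z$ or $E_k$. If $U\le E_k$ lies in neither factor, then $U$ is not conjugate into $\gen z$, and every $g$ with $U^g\le E_k$ centralises $U$.}
\end{enumerate}
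\smallskip

We call $Y\in\mathcal Y$ a \emph{Burnside piece} if $S_Y=\gen s\times F$ is an infinite maximal virtually cyclic subgroup, $Y$ is an $O(\delta)$-neighbourhood of $C_s$, and $N_Y=\gen{s^p}$.

We call $Y$ an \emph{Engel piece of type $(k,C)$} if the following conditions hold. We have $S_Y=H\times F$, with $F$ finite and $H=\gen y*\gen u$ a free product of two groups of order $p$. The set $Y$ is $H$-equivariantly $C$-quasi-isometric to the Bass--Serre tree of $H$. The group $N_Y$ is the kernel of the map $H\to P_k$ with $y\mapsto y$ and $u\mapsto z$. If $k=0$, then $F=1$ and $u$ is conjugate to $y$ in $G$. Finally:
\begin{enumerate}
\item[(R)] if $w\in S_Y$ is loxodromic and $\|w\|\le\pi\sinh\rho$, then $\bar w\in Q_Y$ has infinite order, and every square root of $\bar w$ in $Q_Y$ is the image of a square root of $w$ in $S_Y$.
\end{enumerate}
For both kinds of pieces we require that $F$ moves each point of $Y$ by at most $1$.

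Until the end of the proof of Proposition~\ref{prop:fill}, we assume $(\Pi_k)$, and that $\mathcal Y$ consists of Burnside pieces and Engel pieces of type $(k,C)$. The hypothesis of Lemma~\ref{lem:finite}(b) then holds. For a Burnside piece this is clear. For an Engel piece, a homomorphism from a finite group to $H$ is determined up to conjugacy by its composite with $H\to H/[H,H]$, and this map factors through $P_k$.

For an Engel piece, $Q_Y=P_k\times F$ need not be finite, so we open up the apex. Similar truncations appear in \cite{GMS19}. Let $\hat X$ be $\bar X$ with the open $\eta$-balls around the Engel apices removed, with the induced length metric. The boundary $Z_Y$ of such a ball is $Y/N_Y$, scaled by $\sinh\eta/\sinh\rho$, and the radial projection of the cone to $Z_Y$ does not increase lengths. Properties (i) and (ii) pass to the action of $Q_Y$ on $Y/N_Y$. So we can choose $\eta=\eta(k,C)\le1$ such that the action on $Z_Y$ is normalised. The inclusion $X/K\to\hat X$ is a quasi-isometry, so $\bar G$ acts properly and coboundedly on $\hat X$.

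\begin{lemma}\label{lem:hyp}
The space $\hat X$ is $\delta_2$-hyperbolic for an absolute $\delta_2$.
\end{lemma}

\begin{proof}
Consider a cone with its $\eta$-ball removed. Distances in it are computed in the universal cover of the hyperbolic plane minus a disc. So the distance of two points is, up to $O(1)$, their distance in the full cone plus the distance of their projections in $Z_Y$. For a base point in $Z_Y$, the Gromov product is accordingly, up to $O(1)$, the sum of the Gromov product at the apex and that of the projections. The first summand vanishes unless the projections are $O(1)$-close.

Given three points $x,x',x''$, we check the hyperbolicity inequality with $x'$ in the middle. If the first summand is non-zero for both $(x,x')$ and $(x',x'')$, the inequality follows from that of the full cone. Otherwise it follows from that of $Z_Y$. So all balls of radius $\rho/100$ in $\hat X$ are $O(1)$-hyperbolic.

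The space $\bar X$ arises from $\hat X$ by coning off the $Z_Y$. As $\bar X$ and the $Z_Y$ are $O(1)$-hyperbolic, their fundamental groups are normally generated by loops of diameter $O(1)$. A loop of this size near an apex is contractible in $\bar X$. By van Kampen's theorem, $\pi_1(\hat X)$ is normally generated by loops of diameter $O(1)$. Now apply Theorem~\ref{thm:ch}.
\end{proof}

\begin{lemma}\label{lem:sparse}
The group $\bar G$ is sparse.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:finite}(a) and (iii), every finite subgroup is conjugate into a group $E$ that is old, or is $Q_Y$ for a Burnside piece, or is $E_k\times F$ for an Engel piece. All of these are elementary abelian. Define a homomorphism $\phi\colon E\to G$ as, respectively, a lift, the projection to $F$, or the map to $\gen y\times F$ that sends $y$ and $z_k$ to $y$ and is the identity on $F$. The same two references give, for $U\le E$:
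\begin{itemize}
\item if $U$ is old, then $\phi|_U$ is a lift of a conjugate of the inclusion $U\to\bar G$;
\item if $U$ is not old, then it fixes only one apex, and every $g\in\bar G$ with $U^g\le E$ centralises $U$.
\end{itemize}

Given $g_1,\dots,g_r\in\bar G$, put $U_i=\{f\in E:f^{g_i}\in E\}$. We use induction on $r$. If some $U_i$ is not old, all edges labelled $i$ are loops. Without them a component has at most $2^{r-1}-1$ edges, hence at most $2^{r-1}$ vertices. With them it has at most $2^r-1$ edges.

If all $U_i$ are old, Lemma~\ref{lem:finite}(b) gives $h_i\in G$ with $\phi(f^{g_i})=\phi(f)^{h_i}$ for $f\in U_i$. Then $\phi$ maps $\Lambda(E;g_1,\dots,g_r)$ to $\Lambda(\phi(E);h_1,\dots,h_r)$. It is injective on edges, being injective on each $U_i$. The bound follows from that for $G$.
\end{proof}

\begin{lemma}\label{lem:small}
There is an absolute $\ell$ as follows. Let $w\in\bar G$ and $x\in\hat X$ satisfy $|w|_x\le d$. Suppose that $g^2=w$, or that $w$ has finite order and $g\in\gen w$. Then either $|g|_x\le\ell$, or $\gen w$ is not old and fixes a Burnside apex within $\rho+\ell$ of $x$.
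\end{lemma}

\begin{proof}
If $w$ has finite order, its square root is a power of $w$. In this proof, `bounded' means bounded in terms of $d$ alone.

Suppose that $x$ has depth at most $d$. Moving $x$ into $X/K$ and using \eqref{eq:sinh}, we obtain a lift $\tilde w$ with bounded displacement at a point of $X$. If $\tilde w$ has finite order, \eqref{eq:roots} bounds $|g|_x$. If $\tilde w$ is loxodromic and lies in no $S_Y$, then $g$ lifts to a square root of $\tilde w$ by Lemma~\ref{lem:central}, and \eqref{eq:roots} applies again. If $\tilde w\in S_Y$ is loxodromic, then (N2) shows that our point is at bounded distance from $Y$.

So in all remaining cases, after a bounded move, $x$ lies at some radius $r\le\rho$ in the cone of a piece $Y$, and $w\in Q_Y$ moves it by a bounded amount $d'$ within that cone. For a Burnside piece, either $\gen w$ is not old, or $g\in F$ and $|g|_x\le1$.

For an Engel piece we have $g\in Q_Y$, since an element of infinite order fixes at most one apex. If $r\le d'+1$, project $x$ to $Z_Y$ and use \eqref{eq:roots} there. Otherwise the angle between $x$ and $wx$ is less than $\pi$. Then $w$ has a lift $\tilde w\in S_Y$ realising this angle, which moves the corresponding point of $Y$ by less than $\pi\sinh\rho$. By (R), $g$ lifts to a square root of $\tilde w$, or $\tilde w$ has finite order and $g$ lifts to one of its powers. The cone metric is a non-decreasing $1$-Lipschitz function of $d_Y$, so \eqref{eq:roots} gives $|g|_x\le d'+3$.
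\end{proof}

\begin{proposition}\label{prop:fill}
Suppose that every $g\in G$ with $\|g\|<\varepsilon'$ has finite order in $\bar G$.
\begin{enumerate}
\item[(a)] The action of $\bar G$ on $\hat X$ is tame, with constants depending only on $k,C,\varepsilon'$.
\item[(b)] Put $R=\pi\sinh(2d_1)$. For every $B$ there is $J=J(B,k,C,\varepsilon')$ such that the following holds for all $I\ge0$. Let $(y,z)$ be a conjugate pair in $\bar G$ that does not die by time $I+J$ and has $m(y,z_i)\le B$ for $i\le I+J$. Then it is the image of a pair $(\tilde y,\tilde z)$ with $m(\tilde y,\tilde z_i)\le R$ in $X$ for $i\le I$. If $\tilde y$ has finite order, this is a conjugate pair.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) In view of Lemmas~\ref{lem:hyp} and~\ref{lem:sparse}, we must check (T1)--(T3). Lemma~\ref{lem:small} gives (T3).

For (T1), let $g$ have infinite order and $\|g\|\le1/N$. Then $g,\dots,g^N$ move a point $x$ of the axis by at most $d$. If $x$ has depth greater than $d$, then $g\in Q_Y$ for an Engel piece, and $g^N$ moves a point of $Z_Y$ by at most $d$. This bounds $N$, by (T1) for $Z_Y$. Otherwise the small lifts of the $g^i$ are the powers of one element $\tilde g$, and $\varepsilon'\le\|\tilde g\|\le\pi\sinh(2d)/N$ by \eqref{eq:sinh}.

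For (T2), let $g$ and $h$ be non-commuting elements that move two points by at most $d$, and hence the geodesic between them by at most $2d$. Every subsegment of length $\ell$ reaches depth greater than $2d$. For otherwise the small lifts would move two points of $X$ at distance at least $\ell-4d$ by at most $\pi\sinh(3d)$, and would commute by (N1). At each point of depth greater than $2d$, both elements fix the apex. By Lemma~\ref{lem:finite}(a), all these points lie in a single cone, and it belongs to an Engel piece $Y$. So if the geodesic has length $A$, then $g$ and $h$ move two points of $Z_Y$ at distance at least $A-2\ell-2\rho$ by at most $2d$. Now (N1) for $Z_Y$ bounds $A$.

(b) Let $V$ be the set of Burnside apices, and let $\alpha_v$ be the map $Q_Y\to Q_Y/F\cong\Z/p$. By Lemmas~\ref{lem:finite}(a) and~\ref{lem:small}, Lemma~\ref{lem:escape} applies to $\hat X$. Thus, given $J'$, we can choose $J$ so that for each $i\le I+J'$ some $x_i\in\hat X$ is moved by at most $d_1$ by both $y$ and $z_i$.

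If $J'$ is large, then $y$ and $z_i$ fix no common apex for $i\le I$. At a Burnside apex they would commute. At an Engel apex $v$, all later terms fix $v$ as well. For each later $i'\le I+J'$, the elements $y$ and $z_{i'}$ move a point of $\hat X$ of radius at most $\rho/2$ in this cone by at most $2d_1$: take $x_{i'}$ itself, or a point on a geodesic of $\bar X$ from $x_{i'}$ to $v$. Projecting to $Z_Y$ and using (ii), we see that the pair dies, contrary to assumption.

For $i<I$, both $y$ and $z_{i+1}$ move $[x_i,x_{i+1}]$ by at most $4d_1$. By the previous paragraph, this geodesic has depth at most $4d_1$, and each $x_i$ with $i\le I$ has depth at most $d_1$. Lift the path through $x_0,\dots,x_I$, and let $\tilde y,\tilde z$ be the small lifts at its origin. If $\tilde y,\tilde z_i$ are the small lifts at $\tilde x_i$, then so is $\tilde z_{i+1}$, and $\tilde y,\tilde z_{i+1}$ remain the small lifts up to $\tilde x_{i+1}$. By induction and \eqref{eq:sinh}, $m(\tilde y,\tilde z_i)\le R$ for $i\le I$.

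Suppose that $\tilde y$ has finite order, so that $\gen z$ is old. If $\tilde z$ were loxodromic, it would lie in some $S_Y$ by Lemma~\ref{lem:central}, and $Y$ would be a Burnside piece by (R). Then $\tilde z\in N_YF$, which contradicts $\|\tilde z\|\le R$. So $\tilde z$ has finite order, and it is conjugate to $\tilde y$ by Lemma~\ref{lem:finite}(b).
\end{proof}

\subsection*{The groups $P_k$}

\begin{proposition}\label{prop:pk}
Statement $(\Pi_k)$ holds for every $k$.
\end{proposition}

\begin{proof}
The case $k=0$ is clear, as $P_0=(\Z/p)^2$. Assume $(\Pi_k)$, and put
\[
M=\gen{P_k,t\mid tyt^{-1}=z}.
\]
Then $P_{k+1}=M/\gen{\!\gen{t^p}\!}$, with $t$ as its second generator. We obtain both groups from Proposition~\ref{prop:fill}.

Let $G=\gen y*\gen t\cong\Z/p*\Z$ act on the tree with vertices $G/\gen y$ and edges $g[o,to]$, where $o=\gen y$. Give the edges length $10\pi\sinh\rho$, and take $\delta$ tiny. This action is normalised. It satisfies (ii) by Lemma~\ref{lem:escape}, because two elements with a common fixed point commute. Let $H=\gen{y,tyt^{-1}}$. Distinct translates of the subtree $H[o,to]$ share at most a vertex. They are Engel pieces for $P_k$ with $F=1$, and (R) is vacuous. The quotient is $M$. By Proposition~\ref{prop:fill}, $M$ has a tame action satisfying (ii), on a space quasi-isometric to its Cayley graph for $\gen y\cup\{t\}$. All constants are independent of $p$.

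A finite subgroup of $M$ centralising $t$ fixes the axis of $t$ in the Bass--Serre tree of the HNN extension. It is trivial, because $\gen y\cap\gen z=1$. So $\gen t$ is maximal virtually cyclic. Normalise the action. By (N1), after a further rescaling independent of $p$, the translates of a neighbourhood of $C_t$ have overlaps at most $\Delta_0$. For large $p$ they are Burnside pieces to which Theorem~\ref{thm:sc} applies. The quotient is $P_{k+1}$. The resulting space is uniformly quasi-isometric to $\Gamma_{k+1}$, since the orbits of $\gen t$ have been coned off. Proposition~\ref{prop:fill} gives (i) and (ii).

For (iii), note that every finite subgroup of $M$ is conjugate into $E_k$, and that $E_k$ maps isomorphically onto $E_{k+1}$. If $U\le E_k$ lies in neither factor, it fixes only one vertex of the Bass--Serre tree. So every $g\in M$ with $U^g\le E_k$ lies in $P_k$ and centralises $U$. Lemma~\ref{lem:finite} transfers these facts to $P_{k+1}$, and shows that $\gen t$ is not old.
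\end{proof}

\begin{lemma}\label{lem:girth}
Let $H=\gen y*\gen z$ act on its Bass--Serre tree, with edges of length $1$.
\begin{enumerate}
\item[(a)] Non-trivial elements of the kernel of $H\to P_k$ have translation length at least $k$.
\item[(b)] For every $b$ there is $k_0$, independent of $p$, such that $C_H(w)\to C_{P_k}(\bar w)$ is an isomorphism whenever $k\ge k_0$ and $0<\|w\|\le b$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The kernel lies in the term $\gamma_{k+2}(H)$ of the lower central series. Following Magnus, map $y$ and $z$ to $1+\xi$ and $1+\zeta$ in $\mathbb F_p\gen{\xi,\zeta}/(\xi^p,\zeta^p)$. In the image of a word with $s$ syllables, an alternating monomial of degree $s$ has a non-zero coefficient. So the word is not in $\gamma_{s+1}(H)$.

(b) Choose $l$ with $2^l>b$, and define $H_l$ and $T_l$ as in the proof of Lemma~\ref{lem:rigid}. The last argument of Step~2, started at $i=0$, shows that $T_l\cap gT_l$ has diameter at most $2^l$ for $g\notin H_l$. Rescale so that the edges of $T_l$ have length $\Delta_0/2$. Let $\mathcal Y$ consist of the translates of $T_l$, and let $N_{T_l}$ be the kernel of $H_l\to P_{k-l}$. By (a), Theorem~\ref{thm:sc} applies for large $k$, and the quotient is $P_k$. The element $w$ is too short to be conjugate into $H_l$, so Lemma~\ref{lem:central} applies.
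\end{proof}

\section{Construction of infinite Engel groups of prime exponent}\label{sec:construction}

We first fix the remaining absolute constants.

Choose $L\ge L_0$ larger than the constant $d_1$ of Lemma~\ref{lem:escape} for normalised actions. Choose $\lambda\le\delta_0$ with $2^{j+10}L\lambda\le\Delta_0$. We write $\lambda X$ for the rescaled space. In $\lambda X$, the sets $Y(y,z)$ of $L$-pairs are $C$-quasi-isometric to Bass--Serre trees, for an absolute $C$. By Lemma~\ref{lem:girth} we can fix $k\ge1$ such that these sets satisfy (R), and such that non-trivial elements of the kernel of $H\to P_k$ move all points by at least $10\pi\sinh\rho$.

Apply Proposition~\ref{prop:fill} with these $k$ and $C$ and with $\varepsilon'=\lambda L$. By part (a) there are $\mu,\varepsilon\in(0,1]$ such that the action on $\mu\hat X$ is always normalised and satisfies (T1) with constant $\varepsilon$. Let $J$ be given by part (b) for $B=L/\mu$. Let $J'$ be given by Lemma~\ref{lem:escape} for normalised actions and $B=R/\lambda$. Put
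\[
J_1=1+J'+J,\qquad n_0=2J_1+j+k+1.
\]
Finally, choose $p_0$ such that $p_0\lambda\varepsilon\ge10\pi\sinh\rho$ and $(\Pi_k)$ holds for $p\ge p_0$.

\begin{definition}
A normalised action is \emph{good} if
\begin{enumerate}
\item[(G1)] $\|g\|\ge\varepsilon$ for all $g$ of infinite order;
\item[(G2)] every conjugate pair of elements of infinite order dies by time $J_1$ or has $m(y,z_i)\ge L$ for some $i\le J_1$;
\item[(G3)] every conjugate pair dies by time $n_0$ or has $m(y,z_i)\ge L$ for some $i\le2J_1$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:step}
Let $p\ge p_0$, and let $G$ have a good action on $X$. Then a quotient $\bar G$ has a good action on a space $X'$, with an equivariant $\frac12$-Lipschitz map $X\to X'$, such that:
\begin{enumerate}
\item[(a)] if $\|g\|\le L$, then $\bar g^p=1$;
\item[(b)] a conjugate pair of elements of finite order with $m(y,z)<L$ dies in $\bar G$ by time $n_0$;
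\item[(c)] if $g\ne1$ moves some point of $X$ by at most $4L$, then $\bar g\ne1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take a Burnside piece for every maximal virtually cyclic subgroup that contains a loxodromic $s$ with $\|s\|\le L$. Next choose a set of $L$-pairs that is maximal subject to the following condition: for two different chosen pairs, all translates of their sets $Y$ have overlap less than $2^{j+5}L$. Take all translates of these sets as Engel pieces. By Lemma~\ref{lem:rigid}(a), they have the required stabilisers. There are finitely many orbits of pieces, since the action is proper and cobounded.

Two Engel pieces have overlap less than $2^{j+5}L$, by our choice and Lemma~\ref{lem:rigid}(a). Two Burnside pieces have overlap at most $200L$, by (N1). Suppose that the Burnside piece of $s$, where $\|s\|\le L$, has overlap greater than $2^{j+9}L$ with an Engel piece $Y$. Then $\ov(Y,sY)\ge2^{j+5}L$, so $s\in H\times F$. This is impossible, as loxodromic elements of $H\times F$ have $\|s\|\ge2^jL$. Together with (G1) and the choice of $k$ and $p_0$, this verifies the hypotheses of Theorem~\ref{thm:sc} in $\lambda X$.

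Let $\bar G$ be the quotient, and put $X'=\mu\hat X$. The new action is normalised and satisfies (G1). Statement (a) holds by construction, and (c) follows from Theorem~\ref{thm:sc}(c).

Every chosen pair dies in $\bar G$ by time $j+k$. By maximality and Lemma~\ref{lem:rigid}(b), every $L$-pair dies by time $j+k+1$. Let $(y,z)$ be as in (b), and suppose that it does not already die in $G$ by time $n_0$. By (G3) there is a first $i\le2J_1$ with $m(y,z_i)\ge L$. Then $m(y,z_i)\le3L$, so $(y,z_i)$ is an $L$-pair. This proves (b).

It remains to prove (G2) and (G3) for $X'$. Let $I\ge1$. Let $(y,z)$ be a conjugate pair in $\bar G$ that does not die by time $I+J'+J$, and has $m(y,z_i)<L$ in $X'$ up to that time. Proposition~\ref{prop:fill}(b) gives a lift with $m(\tilde y,\tilde z_i)\le R/\lambda$ in $X$ for $i\le I+J'$. The lift does not die in this time either. So Lemma~\ref{lem:escape} yields
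\begin{equation}\label{eq:close}
m(\tilde y,\tilde z_i)<L\quad\text{for }1\le i\le I,
\end{equation}
and also for $i=0$ if $\tilde y$ has finite order.

Take $I=1$. Then $\|\tilde y\|<L$, so $y$ has finite order by (a). This proves (G2).

Take $I=J_1+1$, so that $I+J'+J=2J_1$. By \eqref{eq:close} and (G2) for $X$, applied to $(\tilde y,\tilde z_1)$, the element $\tilde y$ has finite order. Thus $(\tilde y,\tilde z)$ is a conjugate pair with $m(\tilde y,\tilde z)<L$. By (b), $(y,z)$ dies by time $n_0$. This proves (G3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G_0$ be free on $a,b$, and let $X_0$ be its Cayley tree with edges of length $L$. This action is good. Proposition~\ref{prop:step} produces quotients $G_0\to G_1\to\cdots$ and spaces $X_0\to X_1\to\cdots$. Let $G_\infty$ be the direct limit, and let $x_i\in X_i$ be the image of the base vertex.

For each $g\in G_0$ we have $|g|_{x_i}\to0$. By (a), $G_\infty$ satisfies $x^p=1$. By (a) and (b), every conjugate pair dies in $G_\infty$ by time $n_0$. So $G_\infty$ is $n$-Engel for $n=n_0+2$. By (c), $[a,b]\neq1$ in $G_\infty$. If $G_\infty$ were finite, it would be finitely presented, hence equal to some $G_i$. But finite sparse groups are abelian. So $G_\infty$ is infinite.

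By Kostrikin's theorem \cite{Kos90}, $G_\infty$ has a smallest subgroup of finite index. This subgroup is finitely generated and non-trivial, and has no non-trivial finite quotient. Its quotient by a maximal normal subgroup is the required simple group.
\end{proof}

\section{Free subsemigroups}

To prove Theorem~\ref{thm:positive}, we follow the positive words in $a$ and $b$ through the construction. Burnside relations do not affect words that are short compared with $p$. Engel relations do not affect positive words at all, because an Engel tree contains long segments together with their reverses. We need a form of bounded penetration for the cone-off.

\begin{lemma}\label{lem:compare}
In the situation of Theorem~\ref{thm:sc} there is an absolute $C_1$ as follows. For $x,x'\in X$, every point of $X$ on an $\dot X$-geodesic from $x$ to $x'$ is within $X$-distance $C_1$ of an $X$-geodesic from $x$ to $x'$.
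\end{lemma}

\begin{proof}
When uniformly quasi-convex subsets of a hyperbolic space are coned off, the old and new geodesics with given ends are at bounded Hausdorff distance in the new metric \cite[Section~2]{KR14}. Let $\pi_Y$ be the nearest point projection to $Y$.

If an $\dot X$-geodesic with ends in $X$ stays at distance at least $1$ from the apex over $Y$, then its ends have boundedly close projections to $Y$. Indeed, its parts far from the apex are shadowed by $X$-geodesics that stay away from $Y$, and these have bounded projection. The remaining part has bounded length. Moreover, the other members of $\mathcal Y$ have bounded projection to $Y$, and the cone over $Y$ is crossed with angle at most $\pi$.

Let $c\in X$ lie on the given $\dot X$-geodesic, and let $c'$ be its projection to the $X$-geodesic $[x,x']$. By the result quoted above, $d_{\dot X}(c,c')$ is bounded. If $d_X(c,c')$ is large, an $\dot X$-geodesic from $c$ to $c'$ enters and leaves the cone over some $Y$ at points far apart. Then $\pi_Y(c)$ is far from $\pi_Y(c')$, and hence from $\pi_Y(x)$ and $\pi_Y(x')$. So the given geodesic comes within $1$ of this apex both before and after $c$, which is impossible.
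\end{proof}

Fix an integer $q$. Let $G$ be a quotient of the free group on $a,b$ with a good action on $X$, and let $x$ be a base point moved by at most $L$ by $a$ and $b$. A \emph{positive segment} is an oriented subsegment of a geodesic $[gx,gwx]$, where $g\in G$ and $w$ is a positive word of length at most $q$. Consider the following conditions.
\begin{enumerate}
\item[(S1)] The points $wx$, for positive words $w$ of length at most $q$, are distinct.
\item[(S2)] If $[s,s']$ and $[t,t']$ are positive segments with $|s-t'|\le r$ and $|s'-t|\le r$, then $|s-s'|\le10r+1$.
\end{enumerate}

\begin{proposition}\label{prop:positive}
The absolute constants of Section~\ref{sec:construction} can be chosen so that the following holds for every $q$ and all $p\ge p_1(q)$. The step of Proposition~\ref{prop:step} preserves {\rm(S1)} and {\rm(S2)}, taken together.
\end{proposition}

\begin{proof}
Suppose that a geodesic runs along two consecutive edges of an Engel piece. A rotation about their common vertex carries one to the reverse of the other, up to $O(1)$. By (S2) the geodesic is not positive. So in $\lambda X$, for a positive word $w$ of length at most $q$, the projections of $x$ and $wx$ to an Engel piece are at most $1$ apart. Their projections to a Burnside piece are at most $q+1$ apart.

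Let $\gamma$ be an $\dot X$-geodesic from $ux$ to $wx$, where $u$ and $w$ are positive words of length at most $q$, possibly empty. By Lemma~\ref{lem:compare}, $\gamma$ enters and leaves each Engel cone at points at most $C_2$ apart, where $C_2$ is absolute and independent of $k$. For Burnside cones the bound is $2q+C_2$.

Choose $k$, and then $p$, so large that non-trivial elements of each $N_Y$ move all points by more than $100$ times the sum of $\pi\sinh\rho$ and the relevant bound. Only $p$ depends on $q$. By Theorem~\ref{thm:sc}(b) and (c), the image of $\gamma$ in $\bar X$ is then geodesic on subpaths of length $\rho/100$. For small $\eta$, diverting it around a removed ball adds at most $1$ to its length. We obtain a quasi-geodesic $\hat\gamma$ of $\hat X$ that stays $O(\delta_2)$-close to a geodesic. Its ends are distinct if those of $\gamma$ are. This proves (S1).

Now suppose that two positive segments in $\hat X$ run $O(\delta_2)$-close to each other, in opposite directions, for a length $A$. The same then holds, at distance at most $d$, for translates $\hat\gamma$ and $\hat\gamma'$ of two of the paths above with $u$ empty. Lift them to geodesics $\gamma,\gamma'$ of $\dot X$ that are $d$-close at a point of $X$ near the start of this stretch.

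The lifts stay $d$-close at the regular points of the whole stretch. Along regular parts this follows from Theorem~\ref{thm:sc}(c). After a passage through the cone over $Y$, they are $d$-close up to an element of $N_Y$. That element moves a point of $Y$ by at most twice the sum of $\pi\sinh\rho$ and the bound above, so it is trivial.

We apply \eqref{eq:sinh} near both ends of the stretch, and Lemma~\ref{lem:compare} to $\gamma,\gamma'$ and their subpaths. This yields positive segments $[s,s']$ and $[t,t']$ in $\lambda X$ with
\[
|s-t'|\le C_3,\qquad|s'-t|\le C_3,\qquad|s-s'|\ge A/2-C_3,
\]
where $C_3$ is absolute. By (S2) for $X$, the length $A$ is bounded by an absolute constant. By hyperbolicity, (S2) therefore holds in $\hat X$ with an absolute constant in place of $1$. It holds in $\mu\hat X$ once $\mu$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:positive}]
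Conditions (S1) and (S2) hold for the Cayley tree $X_0$. Let $n=n_0+2$ be given by the constants of Proposition~\ref{prop:positive}. It depends on neither $p$ nor $q$. For $p\ge p_1(q)$, the positive words of length at most $q$ are distinct in every $G_i$, hence in the $n$-Engel group $G_\infty$. So they are distinct in the free $n'$-Engel group on $a,b$ for all $n'\ge n$. As $q$ is arbitrary, the theorem follows.
\end{proof}

\section{Further remarks and questions}

\subsection*{Comparison with the examples of Golod and Petschick}
Those groups have arbitrarily large finite quotients, and they contain finite $p$-subgroups that account for their Engel relations. The group $G_\infty$ has a largest finite quotient. All its finite subgroups are abelian, since each of them lifts to some $G_i$. The Engel growth function proposed in \cite{Pet23} is bounded for $G_\infty$, so this function does not detect nilpotency, even among groups of prime exponent.

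\subsection*{Small Engel lengths}
Our proof gives no useful value of $n$. Several constants come from Theorem~\ref{thm:sc}, and $L_0$ comes from an ultralimit.

\begin{question}
What is the least $n$ for which some $n$-Engel group of finite exponent is not locally finite?
\end{question}

By \cite{HV05}, it is at least $5$.

\subsection*{Other iterated identities}
The results of \cite{Pet23} apply to a wide class of iterated words. Our Lemmas~\ref{lem:escape} and~\ref{lem:rigid} use the particular shape of the commutator.

\begin{question}
For which words $w(x,y)$ does a sufficiently high iterate of $x\mapsto w(x,y)$ give a law of some infinite finitely generated simple group?
\end{question}

\end{document}
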